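\documentclass[a4paper, 11pt]{amsart}

\usepackage{amsmath,amssymb,enumerate,amsthm,mathtools}
\usepackage{microtype}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\IF}{\mathbb F}
\newcommand{\IN}{\mathbb N}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rK}{\mathrm K}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Tracially amenable actions are generically amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

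\begin{document}

\begin{abstract}
We show that an action of a countable group on a unital simple separable nuclear $\cZ$-stable stably finite \Cs-algebra is a limit of amenable actions with the same effect on K-theory and traces if and only if it is amenable on the trace simplex.
Thus, for every countable group and every such algebra, AF or not, the trace simplex is the only obstruction to making an action amenable.
As an application, every unital UCT Kirchberg algebra is a full amalgamated free product of unital simple stably finite \Cs-algebras.
The proof relies on convexity and generalized inductive limits.
\end{abstract}
\maketitle

\section{Introduction}
Amenability for actions on \Cs-algebras goes back to Anantharaman-Delaroche \cite{AD}.
Suzuki \cite{Suzeq} found that non-amenable groups can act amenably on simple \Cs-algebras, and Gabe and Szab\'o \cite{GS} classified the amenable outer actions on Kirchberg algebras.
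Whether examples exist on unital simple stably finite algebras was asked in Problem D of \cite{GGKNV}.
Suzuki \cite{SuzAF} recently answered this by constructing an amenable action of the free group $\IF_2$ on a unital simple AF-algebra.
His proof uses the Cayley tree, and the algebra comes from a generic subshift, so its invariant is not prescribed.
This leaves two questions for a given countable group $\Gamma$ and a given algebra $A$.
\begin{enumerate}
\item Does $\Gamma$ act amenably on $A$?
\item Which actions of $\Gamma$ on the K-theory and the traces of $A$ are induced by amenable actions?
\end{enumerate}

One obstruction is known.
An amenable action is \emph{tracially amenable}, that is, the induced action on the simplex $T(A)$ of tracial states is topologically amenable \cite{GGKNV}.
Gardella, Kranz and Vaccaro \cite{GKV} showed that the converse fails, even for classifiable algebras.
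We prove that the converse holds once each automorphism may be changed by an approximately inner one.
No assumption is made on the group, and the UCT is not needed.

We deduce this from an extension theorem which requires neither nuclearity nor $\cZ$-stability.
Throughout, $\Gamma$ is a countable group, $\cZ$ is the Jiang--Su algebra, and $\gamma$ is the Bernoulli shift of $\Gamma$ on $D:=\bigotimes_{\Gamma\times\IN}\cZ\cong\cZ$.
The remaining terminology is recalled in Section \ref{section:pre}.

\begin{Thm}\label{Thm:ext}
Let $\alpha\colon\Gamma\acts A$ be an action on a unital simple separable \Cs-algebra with $T(A)\neq\emptyset$.
Let $\Gamma$ act on a non-empty metrizable Choquet simplex $K$, and put $X:=T(A)\times K$.
Assume that $K$ is a point or that $\Gamma\acts X$ is amenable.
Then $\alpha\otimes\gamma$ extends to an action $\beta$ on a simple separable $\cZ$-stable \Cs-algebra $B$, containing $A\otimes D$ unitally, with the following properties.
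\begin{enumerate}[\upshape(1)]
\item There is an equivariant unital $\ast$-homomorphism $C(X)\to B_\infty\cap B'$. In particular, $\beta$ is amenable whenever $\Gamma\acts X$ is.
\item There is an equivariant affine homeomorphism $T(B)\cong T(A)\otimes K$ under which restriction to $A$ is the canonical map onto $T(A)$.
\item For every subgroup $\Lambda<\Gamma$ fixing a point of $X$, the inclusion $A\otimes D\subset B$ is a $\Lambda$-equivariant asymptotic homotopy equivalence.
\item If $A$ is nuclear, then so is $B$, and $A\subset B$ is a KK-equivalence.
\end{enumerate}
\end{Thm}

For an action $\alpha\colon\Gamma\acts A$, let $\Act(\alpha)$ be the set of actions $\beta\colon\Gamma\acts A$ such that $\beta_g$ is approximately unitarily equivalent to $\alpha_g$ for every $g$.
It is a Polish space in the point-norm topology.
All its members induce the same action on K-theory and on $T(A)$.
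Our main result is the following.

\begin{Thm}\label{Thm:main}
Let $A$ be a unital simple separable nuclear $\cZ$-stable \Cs-algebra with $T(A)\neq\emptyset$, and let $\alpha\colon\Gamma\acts A$ be any action.
Then a generic $\beta\in\Act(\alpha)$ is amenable on every subgroup of $\Gamma$ which acts amenably on $T(A)$, and on no other subgroup.
In particular, the following are equivalent.
\begin{enumerate}[\upshape(1)]
\item The induced action $\Gamma\acts T(A)$ is amenable.
\item $\Act(\alpha)$ contains an amenable action.
\item Amenability is a generic property in $\Act(\alpha)$.
\end{enumerate}
\end{Thm}
\begin{proof}
Let $\mathcal G$ be the set of $\beta\in\Act(\alpha)$ for which there is an equivariant unital $\ast$-homomorphism $C(T(A))\to A_\infty\cap A'$.
By Section \ref{subsection:ame}, it suffices to show that $\mathcal G$ is a dense $G_\delta$ set.
By the Choi--Effros theorem, $\beta\in\mathcal G$ if and only if, for every $n$, some u.c.p.\ map $C(T(A))\to A$ is multiplicative, central and equivariant with errors less than $1/n$ on the first $n$ terms of fixed dense sequences in $C(T(A))$, $A$ and $\Gamma$.
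For each $n$ this is an open condition on $\beta$.

For density, it is enough to approximate $\alpha$, because $\Act(\alpha')=\Act(\alpha)$ for all $\alpha'\in\Act(\alpha)$.
Apply Theorem \ref{Thm:ext} with $K$ a point.
The inclusion $\iota\colon A\to B$ is invertible on KK-theory and on traces.
By Schafhauser's theorem (Section \ref{subsection:cl}), $\iota$ is a pointwise limit of mutually unitarily equivalent isomorphisms $\varphi_k\colon A\to B$.
Put $\beta^k_g:=\varphi_k^{-1}\beta_g\varphi_k$.
For $a\in A$ we have
\[\|\beta^k_g(a)-\alpha_g(a)\|=\|\beta_g(\varphi_k(a))-\varphi_k(\alpha_g(a))\|\to\|\beta_g(\iota(a))-\iota(\alpha_g(a))\|=0.\]
For fixed $g$, the automorphisms $\beta^k_g$ are mutually unitarily equivalent, so $\beta^k\in\Act(\alpha)$.
Theorem \ref{Thm:ext} (1) gives $\beta^k\in\mathcal G$.
\end{proof}

For AF-algebras this reads as follows.
\begin{Cor}\label{Cor:AF}
Let $A$ be an infinite-dimensional unital simple separable AF-algebra.
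An action of $\Gamma$ on the scaled ordered group $\rK_0(A)$ lifts to an amenable action on $A$ if and only if it lifts to some action on $A$ and is amenable on the state space of $\rK_0(A)$.
\end{Cor}
\begin{proof}
The algebra $A$ is $\cZ$-stable, and $T(A)$ is the state space of $\rK_0(A)$.
\end{proof}
For free groups a lift always exists, by Elliott's classification of AF-algebras.
Applying the corollary to Example E of \cite{GGKNV}, we recover Theorem 1.3 of \cite{SuzAF}.

When the traces are not distinguished by $\rK_0$, question (1) has an answer in terms of the simplex alone.
\begin{Cor}\label{Cor:simplex}
Let $A$ be a finite classifiable \Cs-algebra all of whose tracial states agree on $\rK_0(A)$.
An action $\Gamma\acts T(A)$ is induced by an amenable action on $A$ if and only if it is amenable.
\end{Cor}
\begin{proof}
Necessity is recalled in Section \ref{subsection:ame}.
For sufficiency, let $A_0$ be the classifiable algebra with a unique trace and with the K-theory, unit class and state on $\rK_0$ of $A$.
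Apply Theorem \ref{Thm:ext} to the trivial action on $A_0$ and to $K=T(A)$.
Then $B$ is classifiable and has the invariant of $A$.
Hence there is an isomorphism $A\cong B$ inducing the identification $T(B)\cong K$.
\end{proof}
For example, let $A$ be the classifiable algebra with the scaled K-theory of $\mathbb C$ and with trace simplex $\Prob(\{0,1\}^\IN)$.
The countable groups acting amenably on this one algebra are precisely the exact ones, since these are the groups with an amenable action on a compact space, or equivalently on the Cantor set (see Section 5.1 of \cite{BO}).

Corollary 1.4 of \cite{SuzAF} exhibits a Kirchberg algebra which is a full amalgamated free product of unital simple stably finite \Cs-algebras, and that paper asks which unital Kirchberg algebras arise in this way.
In Section \ref{section:amal} we settle this for algebras satisfying the UCT.
\begin{Cor}\label{Cor:amal}
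Every unital Kirchberg algebra satisfying the UCT is isomorphic to a full amalgamated free product $A_0\ast_A A_1$, where $A\subset A_0,A_1$ are unital inclusions of finite classifiable \Cs-algebras.
\end{Cor}

The algebra $B$ in Theorem \ref{Thm:ext} is a limit of copies of $C(X,A\otimes D)$, following the idea of \cite{Suzeq} of inserting a central copy of an amenable space at each stage.
As noted in \cite{GKV}, equivariant limits of this kind over a boundary cannot be stably finite, unital and simple.
We therefore use a generalized inductive limit in the sense of Blackadar and Kirchberg \cite{BK}, whose connecting maps are only approximately multiplicative and equivariant.
Each connecting map evaluates functions at an approximately central, operator-valued point of the convex set $X$.
One part of this point comes from the center of $A^{\ast\ast}$ and removes the unwanted traces.
Another part has small trace and supplies point evaluations, which make the limit simple as in Goodearl's construction \cite{Goo}.
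It is attached by a slow convex interpolation, in the spirit of Lemma 3.2 of \cite{SuzAF}.
Convexity of $X$ also ensures that no K-theory is created.

\begin{Rem}
Free groups do not suffice for Corollary \ref{Cor:amal} by the crossed product method: for unital simple $A$ with a trace, the Pimsner--Voiculescu sequence shows that $\rK_1(A\rtimes_{\mathrm r}\IF_2)$ has an element of infinite order.
We use $\IZ/2\IZ\ast\IZ/3\IZ$ instead.
\end{Rem}
Theorem \ref{Thm:main} reduces questions (1) and (2) to the problem of lifting an action on the invariant to some action on the algebra.
We do not solve that problem in general, and we do not know whether the UCT can be removed from Corollary \ref{Cor:amal}.

\section{Preliminaries}\label{section:pre}
We refer to \cite{BO} for \Cs-algebras and amenability, and to \cite{Bla} for KK-theory and E-theory.

\subsection*{Conventions}
We put $\IN:=\{1,2,\ldots\}$.
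A property is \emph{generic} if it holds on a dense $G_\delta$ set.
Actions on convex sets are affine.
We often write $ga$ for the image of $a$ under the action of $g$, and $\Gamma$ acts on functions by $(gc)(x):=g(c(g^{-1}x))$.
For a compact convex set $K$, let $\Aff(K)$ be the space of complex continuous affine functions.
For simplices $\Delta$ and $K$, the \emph{tensor product} $\Delta\otimes K$ is the state space of the closed linear span of $\Aff(\Delta)\cdot\Aff(K)$ in $C(\Delta\times K)$.
If one factor is a point, it is the other factor.

We write $B_\infty:=\ell^\infty(\IN,B)/c_0(\IN,B)$, which contains $B$ as the constant sequences.
A map $\varphi$ is \emph{$(\cK,\delta)$-multiplicative} if $\|\varphi(cc')-\varphi(c)\varphi(c')\|\leq\delta$ for all $c,c'\in\cK$.
Pointwise asymptotic estimates for a sequence of linear contractions hold uniformly on compact sets, and we use this without comment.

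\subsection{Amenable actions}\label{subsection:ame}
An action on a compact space $X$ is \emph{amenable} if, for every finite $F\subset\Gamma$ and $\ep>0$, there are a finite set $S\subset\Gamma$ and a continuous map $m\colon X\to\Prob(S)$ with $\|m_{gx}-gm_x\|_1<\ep$ for all $g\in F$ and $x\in X$.
By integration, the action on $\Prob(X)$ is then amenable too.

By Theorem 3.2 of \cite{OS}, an action on a unital \Cs-algebra $B$ is amenable if and only if there is a net of finitely supported $\xi\in\ell^2(\Gamma,B)$ with $\|\xi\|\leq1$ such that $\langle\xi,\xi\rangle\to1$, $\xi b-b\xi\to0$ and $g\xi-\xi\to0$ in norm for all $b\in B$ and $g\in\Gamma$.
We use two consequences.
\begin{itemize}
\item An amenable action on $B$ induces an amenable action on $T(B)$ (Theorem 2.5 of \cite{GGKNV}).
\item If $X$ is a compact metrizable amenable $\Gamma$-space and there is an equivariant unital $\ast$-homomorphism $C(X)\to B_\infty\cap B'$, then $\Gamma\acts B$ is amenable. Indeed, take a u.c.p.\ lift $(\kappa_n)_n$ and put $\xi(h):=\kappa_n(x\mapsto m_x(h)^{1/2})$ for large $n$.
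\end{itemize}

\subsection{Asymptotic morphisms}
An equivariant $\ast$-homomorphism $\iota\colon A\to B$ of separable $\Lambda$-\Cs-algebras is a \emph{$\Lambda$-equivariant asymptotic homotopy equivalence} if there is an equivariant asymptotic morphism $r=(r_t)_{t\geq1}$ from $B$ to $A$ such that $r\iota$ and $\iota r$ are equivariantly homotopic to the identities.
Then $\iota$ and the induced map of full crossed products by $\Lambda$ are invertible in E-theory \cite{GHT}.
For separable nuclear algebras, E-theory agrees with KK-theory (Section 25 of \cite{Bla}).

\subsection{Classification}\label{subsection:cl}
A \emph{finite classifiable} \Cs-algebra is a unital simple separable nuclear $\cZ$-stable \Cs-algebra which satisfies the UCT and has a tracial state.
Its \emph{invariant} consists of $\rK_0$, $[1]$, $\rK_1$, $T$ and the pairing of $T$ with $\rK_0$.
We use the following results.
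\begin{itemize}
\item Any two countable abelian groups, an element $u$ of the first, a non-empty metrizable Choquet simplex, and a pairing sending $u$ to $1$ form the invariant of a finite classifiable algebra \cite{Ell}. Isomorphisms of invariants lift to isomorphisms, and a $\rK_0$-class which is strictly positive on all traces is the class of a projection \cite{CGSTW}.
\item If $E'$ is unital, separable, nuclear and satisfies the UCT, and $E$ is finite classifiable, then every morphism from the Elliott invariant of $E'$ to that of $E$ which sends traces on $E$ to faithful traces is induced by a unital embedding (Corollary C of \cite{CGSTW}).
\item A unital embedding between unital simple separable nuclear $\cZ$-stable \Cs-algebras which is invertible on KK-theory and on traces is approximately unitarily equivalent to an isomorphism (Theorem 3.2 of \cite{Sch}). The UCT is not assumed here.
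\end{itemize}

\section{Proof of Theorem \ref{Thm:ext}}
Put $\Delta:=T(A)$, and write points of $X=\Delta\times K$ as $x=(x_1,x_2)$.
Functions on $\Delta$ or $K$ are also regarded as functions on $X$.
Let $\Omega:=[0,1]^{\Gamma\times\IN}$, with the product Lebesgue measure $\IP$ and the shift $(g\omega)(h,i):=\omega(g^{-1}h,i)$.

For a finite set $F\subset\Gamma$ and $\ep>0$, an \emph{$(F,\ep)$-bump} is a finitely supported function $w\colon\Gamma\to[0,1]$ with $w(1)=1$ and $|w(gh)-w(h)|\leq\ep$ for all $g\in F\cup F^{-1}$ and $h\in\Gamma$.
An example is $\max\{0,1-\ep|h|\}$ on the subgroup generated by $F$, with $|h|$ the word length, extended by zero.

\subsection{Approximately equivariant maps}
The first lemma will be used to remove traces.
Its proof starts with a standard convexity argument in the bidual (cf.\ \cite{OS,GGKNV}), and then gains commutativity by averaging.
\begin{Lem}\label{Lem:theta}
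There are c.p.c.\ maps $\theta_k\colon C(\Delta)\to A$ such that, for all $f,f'\in C(\Delta)$, $a\in A$ and $g\in\Gamma$, the numbers
\begin{gather*}
\|[\theta_k(f),a]\|,\qquad\|g\theta_k(f)-\theta_k(gf)\|,\\
\max_{\tau\in\Delta}\tau(1-\theta_k(1)),\qquad\|[\theta_k(f),\theta_k(f')]\|
\end{gather*}
tend to $0$ as $k\to\infty$.
\end{Lem}
\begin{proof}
Let $p$ be the largest finite central projection of $A^{\ast\ast}$, and let $\mathrm{ctr}$ be the center-valued trace of $pA^{\ast\ast}$.
A character $\chi$ of the center of $pA^{\ast\ast}$ gives the tracial state $a\mapsto\chi(\mathrm{ctr}(pa))$ of $A$.
This defines a continuous equivariant map from the spectrum of that center to $\Delta$.
We thus obtain an equivariant $\ast$-homomorphism $\Theta$ from $C(\Delta)$ to the center of $A^{\ast\ast}$ with $\Theta(1)=p$.

By the nuclearity of $C(\Delta)$ and Kaplansky's density theorem, $\Theta$ is the point-ultraweak limit of a net of c.p.c.\ maps $\theta\colon C(\Delta)\to A$.
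Along this net, $[\theta(f),a]$ and $g\theta(f)-\theta(gf)$ tend to $0$ weakly in $A$.
Since $\tau(p)=1$ for all $\tau\in\Delta$ and every probability measure on $\Delta$ has a barycenter, the functions $\tau\mapsto\tau(1-\theta(1))$ tend to $0$ weakly in $C(\Delta)$.
These expressions are affine in $\theta$.
The Hahn--Banach theorem, applied to finitely many of them at a time, yields a sequence $(\theta'_k)_k$ with the first three properties.

Let $(f_n)_n$ be dense in the unit ball of $C(\Delta)$.
Given $N$, use the first property to choose $N\leq k_1<\cdots<k_N$ successively with
\[\|[\theta'_{k_i}(f_m),\theta'_{k_j}(f_n)]\|\leq1/N\quad\text{for $i<j$ and $m,n\leq N$}.\]
The average $\theta_N:=N^{-1}\sum_i\theta'_{k_i}$ satisfies $\|[\theta_N(f_m),\theta_N(f_n)]\|\leq3/N$ for $m,n\leq N$, and the first three properties are retained.
\end{proof}

The next lemma provides the point evaluations.
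Fix a dense sequence $(x^j)_j$ in $X$.
\begin{Lem}\label{Lem:mu}
There are positive contractions $\mu_k\colon C(X)\to C(\Omega)$ such that
\[\|g\mu_k(f)-\mu_k(gf)\|\to0\quad(f\in C(X),\ g\in\Gamma),\qquad\int\mu_k(1)\,d\IP\to0,\]
and such that for each $j\leq k$ there is $\omega\in\Omega$ with $\mu_k(f)(\omega)=f(x^j)$ for all $f$.
\end{Lem}
\begin{proof}
Let $F_1\subset F_2\subset\cdots$ be finite sets containing $1$ with union $\Gamma$.
Fix $k$, take an $(F_k,1/k)$-bump $w$, and put $S:=F_k\cdot\supp w$.
Choose continuous functions $u_0,\ldots,u_k\colon[0,1]\to[0,1]$ with disjoint supports, each attaining the value $1$, such that $\sum_{j=1}^k\int u_j\leq1/(k|S|)$.
For $1\leq j\leq k$, put
\[p_j(\omega):=u_j(\omega(1,1))\prod_{t\in S^{-1}S\setminus\{1\}}u_0(\omega(t,1)).\]
The functions $hp_j$ ($h\in S$, $1\leq j\leq k$) are pairwise orthogonal.
Indeed, $hp_j$ contains the factor $u_j(\omega(h,1))$, and the factor $u_0(\omega(h',1))$ for each $h'\in S\setminus\{h\}$.
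Define
\[\mu_k(f):=\sum_{j=1}^k\sum_{h\in\Gamma}w(h)f(hx^j)\,hp_j.\]
For $g\in F_k$, the element $g\mu_k(f)$ is given by the formula for $\mu_k(gf)$ with $w(g^{-1}h)$ in place of $w(h)$.
By orthogonality, the two differ by at most $\|f\|/k$.
Also $\int\mu_k(1)\,d\IP\leq1/k$.
Finally, any $\omega$ with $p_j(\omega)=1$ has the last property.
\end{proof}

The next two lemmas produce the factor $K$ in the trace simplex.
They are trivial when $K$ is a point, which is the case needed for Theorem \ref{Thm:main}.
\begin{Lem}\label{Lem:E}
There are maps $E_l\colon C(K)\to\Aff(K)$, each of the form $f\mapsto\sum_{i=1}^rf(y_i)a_i$ with $y_i\in K$, $0\leq a_i\in\Aff(K)$ and $\sum_ia_i=1$, such that
\begin{align*}
\|E_lf-f\|&\to0\quad\text{for $f\in\Aff(K)$},\\
\|gE_lf-E_lgf\|&\to0\quad\text{for $f\in C(K)$ and $g\in\Gamma$}.
\end{align*}
\end{Lem}
\begin{proof}
By \cite{LL}, $K$ is an inverse limit of finite-dimensional simplices with surjective affine connecting maps.
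Let the $y_i$ be lifts of the vertices of the $l$-th simplex, and let the $a_i$ be its barycentric coordinates.
This gives maps $E_l$ with the first property.

If $y\in K$ is extreme, every cluster point of the probability measures $f\mapsto E_lf(y)$ has barycenter $y$, so $E_lf(y)\to f(y)$.
For general $y$, let $\nu_y$ be the unique probability measure on the extreme points with barycenter $y$.
Then
\[E_lf(y)=\int E_lf\,d\nu_y\to\int f\,d\nu_y.\]
Since $\nu_{gy}=g\nu_y$, the bounded sequence $gE_lf-E_lgf$ tends to $0$ pointwise, hence weakly in $C(K)$.
By the Hahn--Banach theorem, suitable convex combinations of the tails of $(E_l)_l$ have both properties.
\end{proof}

Embed $K$ affinely into a Hilbert space so that its diameter is at most $1$.
For a measurable map $\sigma\colon X\times\Omega\to K$ and $f\in C(K)$, put
\[S_\sigma f(x):=\int f(\sigma(x,\omega))\,d\IP(\omega).\]
\begin{Lem}\label{Lem:sigma}
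There are continuous maps $\sigma_k\colon X\times\Omega\to K$ such that
\begin{enumerate}[\upshape(1)]
\item $\max_{v\in X\times\Omega}\|\sigma_k(gv)-g\sigma_k(v)\|\to0$ for all $g\in\Gamma$,
\item $\dist(S_{\sigma_k}f,\Aff(K))\to0$ in $C(X)$ for all $f\in C(K)$,
\item $\|S_{\sigma_k}f-f\|\to0$ for all $f\in\Aff(K)$.
\end{enumerate}
\end{Lem}
\begin{proof}
We may assume that $\Gamma\acts X$ is amenable.
Fix non-empty finite sets $F\subset\Gamma$ and $\cF\subset C(K)$, and $\ep>0$.
By Lemma \ref{Lem:E}, it suffices to find $l\geq1/\ep$ and a continuous map $\sigma$ with
\begin{equation}\label{equation:goal}
\|\sigma(gv)-g\sigma(v)\|\leq2\ep,\qquad\|S_\sigma f-E_lf\|\leq\ep
\end{equation}
for all $g\in F$, $v\in X\times\Omega$ and $f\in\cF$.

We use the well-known coupling by exponential clocks (see \cite{AS}).
The variables $t_j(\omega):=-\log\omega(j)$, $j\in\Gamma\times\IN$, are independent and exponentially distributed.
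For a finitely supported $p\in\Prob(\Gamma\times\IN)$, let $W_p(\omega)$ be the index $j\in\supp p$ minimizing $t_j(\omega)/p(j)$.
Then $W_p$ has law $p$, and $W_{gp}(g\omega)=gW_p(\omega)$ almost surely.
Moreover,
\begin{equation}\label{equation:clock}
\IP(W_p\neq W_q)\leq\|p-q\|_1.
\end{equation}
Indeed, $W_p=W_q=j$ whenever $t_j/(p\wedge q)(j)<t_{j'}/(p\vee q)(j')$ for all $j'\neq j$.
This event has probability at least $(p\wedge q)(j)/\|p\vee q\|_1$, and these numbers sum to at least $1-\|p-q\|_1$.

Fix an $(F,\ep)$-bump $w$, and let $\delta>0$ be small.
Take $m\colon X\to\Prob(S)$ as in Section \ref{subsection:ame} for $F$ and $\delta$.
Choose $l\geq1/\ep$ with $\|hE_lh^{-1}f-E_lf\|<\delta$ for all $h\in S$ and $f\in\cF$.
Write $E_lf=\sum_if(y_i)a_i$, and define
\[p_x(h,i):=m_x(h)a_i(h^{-1}x_2),\qquad\sigma'(x,\omega):=hy_i\quad\text{where }(h,i)=W_{p_x}(\omega).\]
Then $S_{\sigma'}f(x)=\sum_hm_x(h)(hE_lh^{-1}f)(x_2)$, so $\|S_{\sigma'}f-E_lf\|\leq\delta$ for $f\in\cF$.
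For $g\in F$ we have $\|p_{gx}-gp_x\|_1<\delta$.
By (\ref{equation:clock}), for each $x$ the equality $\sigma'(gx,g\omega)=g\sigma'(x,\omega)$ holds outside a set of measure at most $\delta$.

Again by (\ref{equation:clock}), the map $x\mapsto\sigma'(x,\cdot)$ is continuous in $L^1(\IP)$.
Each $\sigma'(x,\cdot)$ has finitely many values, so it is an $L^1$-limit of continuous maps $\Omega\to K$.
Using a partition of unity on $X$, we can therefore approximate $\sigma'$ in $L^1(\IP)$, uniformly in $x$, by a continuous map $\sigma''\colon X\times\Omega\to K$.
Put $d(v):=\max_{g\in F}\|\sigma''(gv)-g\sigma''(v)\|$.
If the approximation is close enough, then
\[\sup_x\int d(x,\omega)\,d\IP(\omega)\leq2|F|\delta,\qquad\|S_{\sigma''}f-E_lf\|\leq2\delta\quad(f\in\cF).\]

It remains to make the equivariance error uniformly small.
For $v=(x,\omega)$, set
\begin{align*}
e(v)&:=\max_{h\in\Gamma}w(h)\min\{1,d(h^{-1}v)/\ep\},\\
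\sigma(v)&:=(1-e(v))\sigma''(v)+e(v)x_2.
\end{align*}
Then $|e(gv)-e(v)|\leq\ep$ for $g\in F$, and $e(v)=1$ if $d(v)\geq\ep$.
Hence
\[\|\sigma(gv)-g\sigma(v)\|\leq(1-e(v))d(v)+|e(gv)-e(v)|\leq2\ep.\]
By the invariance of $\IP$, we have $\int e(x,\omega)\,d\IP(\omega)\leq2|F||\supp w|\delta/\ep$ for all $x$.
Since each $f\in\cF$ is uniformly continuous, the second inequality in (\ref{equation:goal}) holds when $\delta$ is small enough.
\end{proof}

\subsection{The connecting maps}
Decompose $D=\bigotimes_{k\in\IN}D_k$, where each $D_k$ is an equivariant copy of $D$.
By Theorem 2.1 of \cite{Ror}, $C([0,1])$ embeds unitally into $\cZ$ so that the trace restricts to the Lebesgue integral.
Hence each $D_k$ contains an equivariant copy of $C(\Omega)$ on which the trace is given by $\IP$.
Put
\[A_D:=A\otimes D,\qquad C:=C(X,A_D).\]
The algebra $A_D$ is simple, and we identify $T(A_D)$ with $\Delta$.
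The algebra $C$ is generated by $A_D$ and $\Aff(X)$.

Every $f\in\Aff(X)$ can be written as $f_1+f_2$ with $f_1\in\Aff(\Delta)$ and $f_2\in\Aff(K)$, uniquely up to constants.
If $f\geq0$, we can take $f_1,f_2\geq0$.
Therefore the formula
\[\zeta_k(f)(x):=\mu_k(f)+(1-\mu_k(1))\Bigl(\theta_k(f_1)+f_1(x_1)(1-\theta_k(1))+f_2(\sigma_k(x,\cdot))\Bigr)\]
defines a unital positive map $\zeta_k\colon\Aff(X)\to C$, where functions on $\Omega$ are placed in $D_k$.
The maps $\zeta_k$ are the operator-valued points mentioned in the introduction.

We also need homotopies.
Let $\Sigma:=X\times X\times[0,1]^2$, with $\Gamma$ acting on the first two factors.
Define unital positive maps $\eta_k\colon\Aff(X)\to C(\Sigma,A_D)$ by
\begin{align*}
\eta_k(f)(x,o,s,\lambda):={}&(1-s)\bigl((1-\lambda)f(o)+\lambda\zeta_k(f)(x)\bigr)\\
&+s\,\zeta_k(f)\bigl((1-\lambda)o+\lambda x\bigr).
\end{align*}
Let $\eta\colon\Aff(X)\to C(\Sigma,A_D)_\infty$ be the induced map.
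It is equivariant by Lemmas \ref{Lem:theta}, \ref{Lem:mu} and \ref{Lem:sigma}.
Each $\eta_k(f)$ is a combination of $1$, $\theta_k(f_1)$ and $\theta_k(1)$ with uniformly bounded coefficients in $C(\Sigma\times\Omega)\subset C(\Sigma,D_k)$.
So, by Lemma \ref{Lem:theta}, the range of $\eta$ generates a commutative \Cs-algebra which commutes with $A_D$.
A character of this algebra composed with $\eta$ is a state on $\Aff(X)$, that is, a point of $X$.
Thus $\eta$ extends to a $\ast$-homomorphism on $C(X)$, and then to an equivariant unital $\ast$-homomorphism
\[H\colon C\to C(\Sigma,A_D)_\infty\quad\text{with $H(a)=a$ for $a\in A_D$}.\]

The map $H$ is a pointwise limit of maps $c\mapsto\sum_iH(\rho_i)^{1/2}c(z_i)H(\rho_i)^{1/2}$, where $(\rho_i)_i$ is a finite partition of unity on $X$ and $z_i\in X$.
These maps have c.p.c.\ lifts, hence so does $H$ by Arveson's theorem (Lemma C.2 of \cite{BO}).
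After adding a state times the defect of the unit, we obtain a lift consisting of u.c.p.\ maps $H_k\colon C\to C(\Sigma,A_D)$.

Fix $o_0\in X$ and define u.c.p.\ maps on $C$ by
\begin{gather*}
H_k^{o,s,\lambda}(c)(x):=H_k(c)(x,o,s,\lambda),\qquad\psi_k:=H_k^{o_0,1,1},\\
R_{o,\lambda}(c)(x):=c((1-\lambda)o+\lambda x).
\end{gather*}
The sequence $(\psi_k)_k$ induces the $\ast$-homomorphism $C\to C_\infty$ which fixes $A_D$ and sends $f\in\Aff(X)$ to the class of $(\zeta_k(f))_k$.
In particular, it is asymptotically equivariant.
Write $\approx$ when the difference of the two sides tends to $0$ as $k\to\infty$, uniformly in $o$, $s$ and $\lambda$.
For $c\in C$ and $a\in A_D$ we have
\begin{align}
H_k^{o,1,\lambda}(c)&\approx R_{o,\lambda}(\psi_k(c)),&H_k^{o,0,\lambda}(c)&\approx\psi_k(R_{o,\lambda}(c)),\label{equation:s}\\
H_k^{o,s,1}(c)&\approx\psi_k(c),&H_k^{o,s,0}(c)&\approx H_k(c)(o,o,s,0),\label{equation:lambda}\\
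gH_k^{o,s,\lambda}(c)&\approx H_k^{go,s,\lambda}(gc),&H_k^{o,s,\lambda}(a)&\approx a.\label{equation:eq}
\end{align}
Indeed, in each case both sides define $\ast$-homomorphisms into a sequence algebra, and these agree on the generators.

For $c\in C$, define $\widehat c\in C(X\times\Delta)$ by $\widehat c(x,\tau):=\tau(c(x))$.
Every extreme trace of $C$ factors through a fiber, so $\|\widehat c\|=\max_{\tau\in T(C)}|\tau(c)|$.
Let $V\subset C(X\times\Delta)$ be the closed linear span of the functions
\[\widehat{fa}\colon(x,\tau)\mapsto f(x_2)\tau(a)\qquad(f\in\Aff(K),\ a\in A).\]
The state space of $V$ is $\Delta\otimes K$.
\begin{Lem}\label{Lem:psi}
For every $c\in C$, the following hold.
\begin{enumerate}[\upshape(1)]
\item $\liminf_k\min_{x\in X}\|\psi_k(c)(x)\|\geq\|c\|$.
\item $\lim_k\dist(\widehat{\psi_k(c)},V)=0$.
\item $\limsup_k\|\widehat{\psi_k(c)}-\widehat c\|\leq2\dist(\widehat c,V)$.
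\end{enumerate}
\end{Lem}
\begin{proof}
For (1) and (2), we may assume that $c$ is a polynomial in affine functions with coefficients in $A_N:=A\otimes D_1\otimes\cdots\otimes D_N$ for some $N$.
Let $c_k$ be obtained from this polynomial by replacing each affine function $f$ with $\zeta_k(f)$.
Then $\psi_k(c)-c_k\to0$, and $c_k\in C(X\times\Omega,A_N)$ for $k>N$.

(1) For $j\leq k$, take $\omega$ as in Lemma \ref{Lem:mu}.
Then $\zeta_k(f)(x)$ has the value $f(x^j)$ at $\omega$, for every $x$.
Hence $c_k(x,\omega)=c(x^j)$, and the claim follows from the density of $(x^j)_j$.

(2) By linearity, assume that $c=af_1\cdots f_nf'$, where $a\in A_N$, $f_i\in\Aff(\Delta)$, and $f'$ is a product of elements of $\Aff(K)$.
By Lemmas \ref{Lem:theta} and \ref{Lem:mu}, the bounded sequences
\[\zeta_k(f)-\theta_k(f)\quad(f\in\Aff(\Delta)),\qquad\zeta_k(f)-f\circ\sigma_k\quad(f\in\Aff(K))\]
tend to $0$ in the $2$-seminorms of the traces of $C$, uniformly in the trace.
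Since each trace of $A_N\otimes D_k$ is a product trace,
\begin{equation}\label{equation:trace}
\widehat{\psi_k(c)}(x,\tau)-\tau(a\theta_k(f_1)\cdots\theta_k(f_n))\,S_{\sigma_k}f'(x)\to0
\end{equation}
uniformly on $X\times\Delta$.
Now apply Lemma \ref{Lem:sigma} (2).

(3) Let $c_0$ be a linear combination of elements $fa$ with $f\in\Aff(K)$ and $a\in A$.
By (\ref{equation:trace}) and Lemma \ref{Lem:sigma} (3), we have $\widehat{\psi_k(c_0)}\to\widehat{c_0}$.
For any $\tau_k\in T(C)$, every cluster point of $(\tau_k\circ\psi_k)_k$ is a trace.
Hence $\limsup_k\|\widehat{\psi_k(c-c_0)}\|\leq\|\widehat c-\widehat{c_0}\|$, and (3) follows.
\end{proof}

\subsection{The limit}
We first record a compactness argument.
\begin{Lem}\label{Lem:cpt}
For every compact set $\cL\subset C$ and $\ep>0$, there are a compact set $\cK\supset\cL$ and $\delta>0$ with the following property.
If $\varphi$ is a $(\cK,\delta)$-multiplicative u.c.p.\ map from $C$ to a non-zero unital \Cs-algebra $Q$, then
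\[\|\varphi(c)\|\geq\min_{x\in X}\|c(x)\|-\ep,\qquad|\tau(\varphi(c))|\leq\|\widehat c\|+\ep\]
for all $c\in\cL$ and $\tau\in T(Q)$.
\end{Lem}
\begin{proof}
Otherwise, there are asymptotically multiplicative u.c.p.\ maps $\varphi_l\colon C\to Q_l$ which all violate the same inequality, at elements converging to some $c\in\cL$.
They induce a unital $\ast$-homomorphism $C\to\prod_lQ_l/\bigoplus_lQ_l$.
As $A_D$ is simple, its kernel is $C_0(U,A_D)$ for a proper open set $U\subset X$.
Hence $\limsup_l\|\varphi_l(c)\|\geq\min_x\|c(x)\|$.
Also, for $\tau_l\in T(Q_l)$, every cluster point of $(\tau_l\circ\varphi_l)_l$ is a trace, so $\limsup_l|\tau_l(\varphi_l(c))|\leq\|\widehat c\|$.
In either case we have a contradiction.
\end{proof}

Fix dense sequences $(c_i)_i$ in $C$ and $(a_i)_i$ in $A_D$, and finite sets $F_1\subset F_2\subset\cdots$ with union $\Gamma$.
We recursively choose compact sets $\cL_n\subset\cK_n\subset C$, numbers $\delta_n>0$, and a subsequence of $(H_k)_k$.
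From now on, $H_n$ and $\psi_n$ refer to this subsequence.
We put $\psi_{m,n}:=\psi_{n-1}\circ\cdots\circ\psi_m$ and $\psi_{n,n}:=\mathrm{id}$.
The $n$-th step is as follows, with $\cK_0:=\emptyset$ and $\delta_0:=1$.
\begin{enumerate}[(a)]
\item Choose $\cL_n$ containing $\cK_{n-1}$, $a_n$, and $\psi_{m,n}(c_i)$ for all $m,i\leq n$. It must also contain all the elements $H_{n-1}^{o,s,\lambda}(c)\in C$ and all the values of $H_{n-1}(c)$, for $c\in\cK_{n-1}$. In particular, $\psi_{n-1}(\cK_{n-1})\subset\cL_n$.
\item Choose $\cK_n$ and $\delta_n\leq\delta_{n-1}/2$ so that $(\cK_n,2\delta_n)$ has the property in Lemma \ref{Lem:cpt} for $\cL_n$ and $\ep=1/n$.
\item Choose $H_n$ so far along the sequence that it is $(\cK_n,\delta_n)$-multiplicative, and that the equivariance of $\psi_n$, the relations (\ref{equation:s})--(\ref{equation:eq}), and the three estimates in Lemma \ref{Lem:psi} all hold up to $\delta_n$ for $c\in\cK_n$, $a\in\cK_n\cap A_D$ and $g\in F_n$.
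\end{enumerate}
Let $j_n\colon C\to C_\infty$ send $c$ to the class of $(\psi_{n,m}(c))_{m\geq n}$.
These maps are u.c.p., and $j_n=j_{n+1}\circ\psi_n$.
Define $B$ to be the closure of $\bigcup_nj_n(C)$.

Since $\sum_{m\geq n}\delta_m\leq2\delta_n$ and $\cK_m\cup\psi_m(\cK_m)\subset\cK_{m+1}$, telescoping shows that $j_n$ is $(\cK_n,2\delta_n)$-multiplicative and that
\begin{equation}\label{equation:j}
\|gj_n(c)-j_n(gc)\|\leq2\delta_n,\qquad\|j_n(a)-a\|\leq2\delta_n
\end{equation}
for $c\in\cK_n$, $a\in\cK_n\cap A_D$ and $g\in F_n$.

Call $b\in B$ \emph{coherent} if $b=j_m(c_i)$ for some $m$ and $i$.
Such elements are dense in $B$.
We represent $b$ by the sequence $b_n:=\psi_{m,n}(c_i)$, so that for all large $n$
\[b_n\in\cL_n,\qquad b_{n+1}=\psi_n(b_n),\qquad b=j_n(b_n).\]
For coherent $b,b'$ we have $bb'=\lim_nj_n(b_nb'_n)$ and $gb=\lim_nj_n(gb_n)$.
Thus $B$ is a separable $\Gamma$-invariant \Cs-subalgebra of $C_\infty$.
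It contains $A_D$ by (\ref{equation:j}).
Let $\beta$ be the action on $B$.

\begin{proof}[Proof of Theorem \ref{Thm:ext}]
\emph{Simplicity.}
Let $q$ be the quotient map by a proper closed ideal of $B$.
For coherent $b$ and large $n$, applying (b) to $q\circ j_{n+1}$ and then (c) gives
\[\|q(b)\|\geq\min_x\|\psi_n(b_n)(x)\|-\frac1n\geq\|b_n\|-\delta_n-\frac1n\geq\|b\|-\delta_n-\frac1n.\]
So $q$ is isometric, and $B$ is simple.

\emph{Property} (1).
As $\bigcup_n\cK_n$ is dense in $C$, the sequence $(j_n)_n$ defines an equivariant unital $\ast$-homomorphism $C\to B_\infty$.
Let $f\in C(X)$, let $b$ be coherent, and let $n$ be large.
For $c\in\cK_n$ we have
\[\|[j_n(c),b]\|\leq\|[c,b_n]\|+4\delta_n\leq2\|c-f\|\|b_n\|+4\delta_n.\]
Taking $c$ close to $f$ shows that $[j_n(f),b]\to0$.
Hence $C(X)$ is mapped into $B_\infty\cap B'$.
The statement on amenability follows from Section \ref{subsection:ame}.

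\emph{Property} (2).
Let $c\in\cK_n$, and put $v_m:=\widehat{\psi_{n,m}(c)}$ for $m\geq n$.
By (c),
\[\dist(v_{m+1},V)\leq\delta_m,\qquad\|v_{m+1}-v_m\|\leq2\dist(v_m,V)+\delta_m.\]
Thus $(v_m)_m$ converges to an element of $V$ whose distance from $\widehat c$ is at most $2\dist(\widehat c,V)+6\delta_n$.
By density, the limit
\[\Phi(b):=\lim_n\widehat{b_n}\in V\]
exists for every $b\in B$ and every representing sequence $(b_n)_n$.
The map $\Phi\colon B\to V$ is unital, positive and equivariant, and $\Phi(bb')=\Phi(b'b)$.
The distance estimate shows that $\Phi(j_n(c))\to\widehat c$ whenever $\widehat c\in V$.
So $\Phi$ has dense range, and $\rho\mapsto\rho\circ\Phi$ is an equivariant continuous affine injection from the state space of $V$ into $T(B)$.

For $\tau\in T(B)$ and coherent $b$, condition (b) gives
\[|\tau(b)|=|\tau(j_n(b_n))|\leq\|\widehat{b_n}\|+1/n\to\|\Phi(b)\|.\]
Hence $\tau=\rho\circ\Phi$ for a unital contractive functional $\rho$ on $V$, and the injection is onto.
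Finally, $\Phi(a)=\widehat a$ for $a\in A$.
This proves (2).

\emph{Property} (3).
We interpolate between consecutive stages, as in Dadarlat's passage from shape theory to asymptotic morphisms \cite{Dad}.
Let $o\in X$ be fixed by $\Lambda$.
Choose a bounded representing sequence $(b_n)_n$ for each $b\in B$.
For $t=n+s$ with $n\in\IN$ and $0\leq s<1$, and for $\lambda\in[0,1]$, put
\[h_t^\lambda(b):=j_{n+1}\bigl(H_n^{o,s,\lambda}(b_n)\bigr)\in B,\qquad r_t(b):=H_n(b_n)(o,o,s,0)\in A_D.\]
Both expressions are u.c.p.\ in $b_n$.
Hence they are asymptotically independent of the representing sequence, and it suffices to verify asymptotic identities on coherent elements.
All estimates below are uniform in $\lambda$.

For coherent $b$ and large $n$, the element $H_n^{o,s,\lambda}(b_n)$ lies in $\cK_{n+1}$.
By (c) and (\ref{equation:j}), $h_t^\lambda$ is therefore asymptotically multiplicative and $\Lambda$-equivariant.
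It is also asymptotically linear and $\ast$-preserving, and it is continuous in $(t,\lambda)$ apart from jumps at integers $t=n$.
By (\ref{equation:s}), the left limit at $n$ is within $\delta_{n-1}$ of
\[j_n\bigl(R_{o,\lambda}(\psi_{n-1}(b_{n-1}))\bigr)=j_n(R_{o,\lambda}(b_n)),\]
while the value at $n$ is within $\delta_n$ of $j_{n+1}(\psi_n(R_{o,\lambda}(b_n)))$, which is the same element.
So the jumps tend to $0$.
After a piecewise linear correction which vanishes at infinity, $h$ is a $\Lambda$-equivariant asymptotic morphism from $B$ to $C([0,1],B)$.

By (\ref{equation:lambda}), we have $h_t^1(b)\to b$ and $h_t^0(b)-j_{n+1}(r_t(b))\to0$.
For coherent $b$ and large $n$, we have $r_t(b)\in\cK_{n+1}\cap A_D$, so (\ref{equation:j}) gives $h^0_t(b)-r_t(b)\to0$.
Consequently $r$, after the same kind of correction, is an equivariant asymptotic morphism from $B$ to $A_D$.
Its composition with the inclusion is homotopic to $\mathrm{id}_B$ through $h$.
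By (\ref{equation:eq}), $r_t(a)\to a$ for $a\in A_D$.
This proves (3).

\emph{Property} (4).
The limit of a generalized inductive system of nuclear \Cs-algebras with c.p.c.\ connecting maps is nuclear (Proposition 5.1.3 of \cite{BK}).
So $B$ is nuclear if $A$ is.
Then $A_D\subset B$ is a KK-equivalence by (3) for the trivial subgroup.
So is $A\subset A_D$, because $D\cong\cZ$.

Finally, to obtain $\cZ$-stability, replace $(B,\beta)$ with $(B\otimes D,\beta\otimes\gamma)$, and identify $D\otimes D$ equivariantly with $D$.
Since $D$ is simple and nuclear with a unique trace, all the properties above are preserved.
\end{proof}

\section{Proof of Corollary \ref{Cor:amal}}\label{section:amal}
Let $P$ be a unital Kirchberg algebra satisfying the UCT.
Put $\Lambda_p:=\IZ/p\IZ$ and $\Gamma:=\Lambda_2\ast\Lambda_3$.
Let $\partial\Gamma$ be the Cantor set of infinite reduced words in the non-trivial elements of $\Lambda_2$ and $\Lambda_3$.
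The action $\Gamma\acts\partial\Gamma$ is faithful and amenable (see Section 5.3 of \cite{BO}).
Let $Y_p$ be the set of words whose first letter is not in $\Lambda_p$.
Then $Y_p$ is a clopen fundamental domain for $\Lambda_p$, and $\partial\Gamma=Y_2\sqcup Y_3$.

Let $C(\partial\Gamma,\IQ)$ denote the locally constant rational-valued functions, and consider the $\Gamma$-modules
\[M_0:=C(\partial\Gamma,\IQ)\oplus(\IZ[\Gamma]\otimes\rK_0(P)),\qquad M_1:=\IZ[\Gamma]\otimes\rK_1(P).\]
Together with the unit class $(1,0)$, the simplex $\Prob(\partial\Gamma)$ and the pairing $\langle\mu,(f,m)\rangle:=\mu(f)$, they form an invariant $\mathcal I$ on which $\Gamma$ acts.
We write $M_\Lambda$ for the coinvariants of a $\Lambda$-module $M$.
\begin{Lem}\label{Lem:lift}
Let $A$ be the finite classifiable algebra with invariant $\mathcal I$, and let $\Lambda$ be $\Lambda_2$ or $\Lambda_3$.
Then $\Lambda\acts\mathcal I$ lifts to an action on $A$ such that $(A\otimes D)\rtimes\Lambda$ satisfies the UCT and the inclusion of $A$ identifies $\rK_i((A\otimes D)\rtimes\Lambda)$ with $(M_i)_\Lambda$ for $i=0,1$.
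\end{Lem}
\begin{proof}
Write $\Lambda=\Lambda_p$, and let $\Gamma_p$ be a set of representatives for $\Lambda\backslash\Gamma$.
Replacing $\partial\Gamma$ with $Y_p$ and $\IZ[\Gamma]$ with $\IZ[\Gamma_p]$ in the definition of $\mathcal I$ gives the invariant of a finite classifiable algebra $E$.
The algebra $E':=C(\Lambda,E)$, with the translation action, has invariant $\mathcal I$, equivariantly for $\Lambda$.

Fix a $\Lambda$-invariant $\nu\in\Prob(\partial\Gamma)$ with full support and with rational values on clopen sets.
For rational $0<t\leq1$, define an equivariant endomorphism $L_t$ of $\mathcal I$ by
\[(f,m)\mapsto(tf+(1-t)\nu(f),m)\ \text{ on }M_0,\qquad\mu\mapsto t\mu+(1-t)\nu\ \text{ on traces},\]
and by the identity on $M_1$.
Then $L_sL_t=L_{st}$, and $L_t$ is bijective on K-theory.
If $t<1$, it sends all traces to faithful traces of $E'$.

Choose positive rationals $t_1<t_2<\cdots$ tending to $1$.
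By Section \ref{subsection:cl}, there are unital embeddings $\varphi_n\colon E'\to E$ inducing $L_{t_n/t_{n+1}}$ followed by evaluation at $1\in\Lambda$.
The formula $\varphi'_n(a)(h):=\varphi_n(h^{-1}a)$ defines an equivariant endomorphism of $E'$ inducing $L_{t_n/t_{n+1}}$.
It sends non-zero elements to full elements.
Hence $\varinjlim(E',\varphi'_n)$ is finite classifiable.
The maps $L_{t_n}$ identify its invariant equivariantly with $\mathcal I$.
On traces, this is because every compatible sequence has the form $(t_n\mu+(1-t_n)\nu)_n$, where $\mu$ is any cluster point of the sequence.
We may thus identify the limit with $A$.

The $\Lambda$-algebra $E'\otimes D$ is induced from the trivial subgroup.
So its crossed product is isomorphic to the $p\times p$ matrices over $E\otimes D$, and the K-theory of this crossed product is given by the coinvariants.
The remaining assertions follow by passing to the limit.
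\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:amal}]
The two actions in Lemma \ref{Lem:lift} generate an action of $\Gamma$ on $A$ which lifts $\Gamma\acts\mathcal I$.
Apply Theorem \ref{Thm:ext} with $K$ a point, and tensor the result with the trivial action on $\cZ$.
We obtain an amenable action on a finite classifiable algebra $B$ with invariant $\mathcal I$, all of whose crossed products are $\cZ$-stable.
Each $g\neq1$ acts non-trivially on traces, hence by an outer automorphism.
So the reduced crossed products are simple \cite{Kis}.
By amenability, they are nuclear and equal to the full crossed products \cite{AD}.

The finite group $\Lambda_p$ fixes a trace.
By Theorem \ref{Thm:ext} (3) and Lemma \ref{Lem:lift}, the algebra $B_p:=B\rtimes\Lambda_p$ is finite classifiable, with $\rK_i(B_p)=(M_i)_{\Lambda_p}$.
Since $\Gamma$ is non-amenable, it fixes no trace of $B$.
Thus
\[B\rtimes\Gamma=B_2\ast_BB_3\]
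is traceless, and is a Kirchberg algebra by Corollary 5.1 of \cite{Ror}.
For groups with the Haagerup property, the UCT passes from the crossed products by finite subgroups to the crossed product by the whole group (\cite{HK} and Corollary 9.4 of \cite{MN}).
Every finite subgroup of $\Gamma$ is trivial or conjugate to some $\Lambda_p$, so $B\rtimes\Gamma$ satisfies the UCT.

By Pimsner's exact sequence \cite{Pim}, the K-theory of $B\rtimes\Gamma$ is computed from the maps
\[M_i\to(M_i)_{\Lambda_2}\oplus(M_i)_{\Lambda_3},\qquad m\mapsto([m],-[m]).\]
On $\IZ[\Gamma]\otimes\rK_i(P)$, this is the chain complex of the Bass--Serre tree with coefficients in $\rK_i(P)$.
It is injective with cokernel $\rK_i(P)$.

On $C(\partial\Gamma,\IQ)$, the map is bijective.
To see this, identify the $\Lambda_p$-coinvariants with $C(Y_p,\IQ)$ by summing over orbits.
Up to a sign on $Y_3$, the map becomes $1+J$, where $Jf(x)$ is the sum of $f(hx)$ over the letters $h$ which can be prefixed to $x$.
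We have $J1_{Y_2}=2\cdot1_{Y_3}$ and $J1_{Y_3}=1_{Y_2}$, so $1+J$ is invertible on the span of these two functions.
A function depending on the first $n$ letters is sent into this span by $J^n$.
Hence $J$ is locally nilpotent on the quotient, and $1+J$ is bijective.

It follows that $\rK_i(B\rtimes\Gamma)\cong\rK_i(P)$, and that the map from $\rK_0(B)$ kills $C(\partial\Gamma,\IQ)$ and is onto.
Choose $m$ so that $(1,m)\in M_0$ is sent to $[1_P]$.
This class is strictly positive on traces, so it is represented by a projection $q\in\mathbb M_r(B)$ for some $r$.
By the Kirchberg--Phillips theorem \cite{Phi}, $q\mathbb M_r(B\rtimes\Gamma)q\cong P$.

Since $q$ is full in $\mathbb M_r(B)$, induction along the bimodule $qB^r$ matches pairs of representations of $B_2$ and $B_3$ agreeing on $B$ with pairs of representations of $q\mathbb M_r(B_2)q$ and $q\mathbb M_r(B_3)q$ agreeing on $q\mathbb M_r(B)q$.
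Therefore
\[P\cong q\mathbb M_r(B_2)q\ast_{q\mathbb M_r(B)q}q\mathbb M_r(B_3)q,\]
and all three corners are finite classifiable.
\end{proof}

\end{document}
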